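\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Subexponential growth of Lie algebras satisfying a polynomial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finitely generated Lie algebra which satisfies a non-trivial polynomial identity has subexponential growth, over any field. The bound is explicit, and its form is the one attained by free solvable Lie algebras. It follows that the enveloping algebra of a Lie algebra with an identity is an Ore domain, and that a finitely generated pro-$p$ group either contains a non-abelian free group or has subexponential graded growth.
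\end{abstract}

\section{Introduction}

\subsection{Some history}

In 1957, A.~Shirshov proved his height theorem \cite{Sh}. One consequence is that a finitely generated associative algebra which satisfies a polynomial identity has polynomial growth (see also \cite{Be}). The proof is combinatorial. The identity allows one to rewrite any word which contains many consecutive blocks in the wrong order, and few words avoid this pattern.

Lie algebras behave differently. The free solvable Lie algebra of derived length $3$ on two generators already grows faster than every polynomial. In 1976, M.~Smith showed that the enveloping algebra of a Lie algebra of subexponential growth has subexponential growth \cite{Sm}. In 1984, A.~Lichtman proved that all finitely generated solvable Lie algebras have subexponential growth \cite{Li}. In the 1990s, V.~Petrogradsky introduced a scale of intermediate growth types, built from iterated logarithms, and located the free solvable and free polynilpotent Lie algebras on it \cite{P96,P99}. These results proceed along a series of ideals with abelian or nilpotent factors. A general identity provides no such series.

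A parallel line of work counts multilinear elements of degree $n$ in $n$ variables. For an associative algebra with an identity, A.~Regev showed that the resulting codimensions are at most exponential in $n$ \cite{Re}. For a Lie algebra with an identity, A.~Grishkov \cite{Gr} and Yu.~Razmyslov \cite{Ra} showed that they are eventually less than $n!/r^n$, for every $r$. Petrogradsky made this quantitative \cite{P97}. Such estimates hold for arbitrary identities, but they are much larger than the number of all words of length $n$ in a fixed finite alphabet.

Together, these works raise the following questions.
\begin{itemize}
\item Does every finitely generated Lie algebra with an identity have subexponential growth?
\item If so, is its growth bounded by a function from Petrogradsky's scale?
\item Does its enveloping algebra satisfy the Ore condition, as it does in the solvable case?
\end{itemize}
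To our knowledge, these questions have remained open for general identities. We answer all three in the affirmative.

\section{The growth of Lie algebras with an identity}\label{sec-over}

Throughout, $K$ is an arbitrary field. For a Lie algebra $L$ over $K$ generated by $a_1,\dots,a_k$, let $\gamma_L(n)$ be the dimension of the span of the commutators of length at most $n$ in these generators. The growth is \emph{subexponential} if $\log\gamma_L(n)=o(n)$. We write $\log^{(q)}$ and $\exp^{(q)}$ for the $q$-fold iterates of $\log$ and $\exp$.

The levels $q\ge4$ of Petrogradsky's scale consist of the functions
$$\Phi^q_\alpha(n)=\exp\left(\frac{n}{(\log^{(q-3)}n)^{1/\alpha}}\right),\qquad \alpha>0.$$
The $q$-dimension $\operatorname{Dim}^qL$ is the infimum of those $\alpha$ for which $\gamma_L(n)\le\Phi^q_\alpha(n)$ for all large $n$. For the free solvable Lie algebra of derived length $q\ge4$ on $k\ge2$ generators, Petrogradsky \cite{P99} proved that
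\begin{equation}\label{solv}
\log\gamma_L(n)=(c+o(1))\frac{n}{(\log^{(q-3)}n)^{1/k}},\qquad c>0.
\end{equation}
This algebra satisfies an identity of degree $2^q$.

We show that if a finitely generated Lie algebra $L$ satisfies any non-trivial identity of degree at most $d$, where $d\ge4$, then for large $n$,
$$\log\gamma_L(n)\le C\frac{n}{(\log^{(d-3)}n)^{1/(d-2)}}.$$
Thus the scale designed for solvable Lie algebras bounds all finitely generated Lie algebras with an identity. By (\ref{solv}), no fixed number of iterated logarithms would serve for all identities.

The proof has two steps. The first is classical: an identity of degree $m$ allows one to rewrite any word containing $m$ consecutive Lyndon words in increasing order. This use of Lyndon words comes from Shirshov's methods, and it underlies the multilinear estimates in \cite{Ra,P97}.

The second step counts the remaining words. When all letters are distinct, a Lyndon word is simply a word whose first letter is the smallest, and deleting that letter gives an induction on $m$. Over a fixed alphabet the smallest letter is repeated and this induction breaks down. We restore it by recoding each Lyndon word in an infinite weighted alphabet built from its own prefixes. The recoding lowers $m$ by one and multiplies the generating function of the alphabet by only $1/(1-x)$.

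\section{Preliminaries}

\subsection{Identities and weak identities}\label{sec-id}

Let $A$ be an associative $K$-algebra with unit, generated by $a_1,\dots,a_k$. Let $V_n$ be the span of the products of at most $n$ generators, including the empty product. Let $\mathfrak g\subset A$ be the Lie algebra generated by $a_1,\dots,a_k$ under the bracket $[a,b]=ab-ba$.

\begin{definition}
A \emph{weak identity} of the pair $(A,\mathfrak g)$ is a non-zero element $f$ of a free associative algebra over $K$ which vanishes whenever its variables take values in $\mathfrak g$.
\end{definition}

If $A\neq0$ and there is a weak identity of degree at most $m$, then there is one of the form
\begin{equation}\label{multi}
x_1x_2\cdots x_m+\sum_{\sigma\in S_m,\ \sigma\ne1}\alpha_\sigma\,x_{\sigma(1)}x_{\sigma(2)}\cdots x_{\sigma(m)}.
\end{equation}
We recall the argument, which works over every field. If a variable occurs in some monomials of $f$ but not in all, set it equal to $0$. We may thus assume that each variable occurs in every monomial. If $f$ has degree at least $2$ in $x$, replace it by $f(x+x')-f(x)-f(x')$. This polynomial is non-zero, its degree is no larger, and it has one more variable, with each variable again occurring in every monomial. Repeating, we reach a multilinear identity. Multiplying by new variables, renumbering and rescaling gives (\ref{multi}).

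A non-trivial identity of a Lie algebra $L$ is a non-zero element of a free Lie algebra which vanishes on $L$. We view the free Lie algebra inside the free associative algebra. The same procedure, with brackets in place of the final multiplications, turns an identity of degree at most $d$ into a multilinear Lie identity of degree $d$.

\begin{example}[The enveloping algebra]\label{ex-U}
An identity of $L$ of degree $d$ is a weak identity of degree $d$ for the pair $(U(L),L)$, where $U(L)$ is the universal enveloping algebra.
\end{example}

\begin{example}[The adjoint algebra]\label{ex-ad}
By the Jacobi identity, a multilinear Lie identity of degree $d$ can be written as
$$\sum_{\sigma\in S_{d-1}}\alpha_\sigma\,(\ad x_{\sigma(1)})\cdots(\ad x_{\sigma(d-1)})\,y,$$
where the $\alpha_\sigma$ are not all zero. Let $A\subset\operatorname{End}_K(L)$ be the algebra with unit generated by $\ad L$. Then $(A,\ad L)$ has a weak identity of degree $d-1$.
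\end{example}

\begin{example}[The Weyl algebra]
Let $K$ have characteristic $0$ and let $A$ be generated by $t$ and $d/dt$. Then $[[x,y],z]$ is a weak identity, although $A$ satisfies no polynomial identity. So Shirshov's theorem does not apply to algebras with a weak identity.
\end{example}

\subsection{Lyndon words}

An \emph{alphabet} is a totally ordered set $X$ in which each letter $a$ has a positive integer weight $|a|$, with finitely many letters of each weight. The \emph{weight} $|w|$ of a word is the sum of the weights of its letters. Its \emph{length} is the number of its letters. A \emph{factor} of $w$ is a block of consecutive letters of $w$.

Write $u\ll v$ if $u=pau'$ and $v=pbv'$ for some words $p,u',v'$ and letters $a<b$. This relation is transitive, and it persists when arbitrary words are appended to $u$ and to $v$. The lexicographic order is defined by declaring that $u<v$ if $u\ll v$ or $u$ is a proper prefix of $v$.

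A non-empty word $u$ is a \emph{Lyndon word} if $u<v$ for each non-empty proper suffix $v$ of $u$. Since $v$ is shorter than $u$, this is the same as $u\ll v$. We use the following standard facts; see \cite[Chapter 5]{Lo}.
\begin{itemize}
\item[(L1)] Every word is, in a unique way, a product of a non-increasing sequence of Lyndon words.
\item[(L2)] If $u<v$ are Lyndon words, then $uv$ is a Lyndon word. In particular, $uv\ll vu$. Every Lyndon word of length at least $2$ is such a product $uv$.
\item[(L3)] For each Lyndon word $u$ there is an iterated commutator $P_u$ of letters such that, in the free associative algebra, $P_u-u$ is a linear combination of words which have the same length as $u$ and are larger than $u$.
\end{itemize}

\begin{definition}
An \emph{$m$-chain} is a word $u_1u_2\cdots u_m$, where $u_1<u_2<\dots<u_m$ are Lyndon words. Let $W_m(X)$ be the set of words over $X$ in which no factor is an $m$-chain.
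\end{definition}

Every factor of a word in $W_m(X)$ is in $W_m(X)$. Since letters are Lyndon words, $W_1(X)$ contains only the empty word.

\section{Algebras with a weak identity}

\subsection{Leading words of commutators}

Let $X_0=\{1<2<\dots<k\}$, with all weights equal to $1$. We evaluate words over $X_0$ in $A$ by sending $i$ to $a_i$.

\begin{lemma}\label{lem-span}
If $(A,\mathfrak g)$ has the weak identity {\rm(\ref{multi})}, then $V_n$ is spanned by the values of the words in $W_m(X_0)$ of length at most $n$.
\end{lemma}

\begin{proof}
Let $w=w'u_1\cdots u_mw''$, where $u_1<\dots<u_m$ are Lyndon words. By (L3), the product $P_{u_{\sigma(1)}}\cdots P_{u_{\sigma(m)}}$ equals $u_{\sigma(1)}\cdots u_{\sigma(m)}$ plus a combination of larger words of the same length.

If $\sigma\ne1$, we can sort $u_{\sigma(1)},\dots,u_{\sigma(m)}$ into increasing order by exchanging adjacent terms which are out of order. By (L2), each exchange makes the concatenated word strictly smaller. Hence
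$$u_1\cdots u_m<u_{\sigma(1)}\cdots u_{\sigma(m)}.$$

The values of the $P_{u_i}$ lie in $\mathfrak g$. Substitute them into (\ref{multi}) and multiply by $w'$ on the left and $w''$ on the right. This expresses the value of $w$ as a combination of values of larger words of the same length. There are finitely many words of each length, so the rewriting terminates.
\end{proof}

\subsection{Statements of the main results}

\begin{theorem}[Weak identities]\label{th-weak}
For all $k\ge1$ and $m\ge3$ there is $n_0(k,m)$ with the following property. If $A$ is generated by $k$ elements and $(A,\mathfrak g)$ has a weak identity of degree at most $m$, then
$$\dim V_n\le\exp\left(5n\left(\frac{k}{\log^{(m-2)}n}\right)^{1/(m-1)}\right)\quad\text{for all }n\ge n_0(k,m).$$
\end{theorem}

\begin{theorem}[Lie identities]\label{th-Lie}
Let $L$ be a Lie algebra over any field, generated by $k$ elements and satisfying a non-trivial identity of degree at most $d$, where $d\ge4$. There are constants $C,n_0$, depending only on $k$ and $d$, such that
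$$\gamma_L(n)\le\exp\left(\frac{Cn}{(\log^{(d-3)}n)^{1/(d-2)}}\right)\quad\text{for all }n\ge n_0.$$
In particular, $L$ has subexponential growth and $\operatorname{Dim}^dL\le d-2$.
\end{theorem}

The free Lie algebra on two generators has exponential growth, so we obtain a characterization.

\begin{corollary}
A variety of Lie algebras is different from the variety of all Lie algebras if and only if each of its finitely generated members has subexponential growth.
\end{corollary}

\subsection{Recoding a Lyndon word by its own prefixes}

Given an alphabet $X$, define a new alphabet
$$X'=\{(j,c):\ j\in\mathbb Z_{\ge0},\ c\in X\},\qquad |(j,c)|=j+|c|.$$
It is ordered by
$$(j,c)<(j',c')\iff j>j',\ \text{ or }\ j=j'\text{ and }c<c'.$$
Note that the order on the first coordinate is reversed.

Fix a Lyndon word $u=c_1c_2\cdots c_N$ over $X$. Let
$$B(u)=\{c_1\cdots c_i\,c:\ 0\le i<N,\ c\in X,\ c>c_{i+1}\}.$$
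These are the words which follow $u$ for a while and end with a letter larger than the corresponding letter of $u$. Label them by letters of $X'$, setting
$$\lambda(c_1\cdots c_i\,c)=(|c_1\cdots c_i|,\,c).$$
The map $\lambda$ preserves weights. It is injective because weights are positive.

\begin{lemma}\label{lem-blocks}
\begin{enumerate}
\item Each $b\in B(u)$ is a Lyndon word, and $u\ll v$ for every non-empty suffix $v$ of $b$, including $b$ itself.
\item Let $\varphi$ be the substitution which replaces each letter $\lambda(b)$ by the word $b$. On words over $\lambda(B(u))$, the map $\varphi$ is strictly increasing and sends Lyndon words to Lyndon words.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=c_1\cdots c_i\,c$. A non-empty proper suffix of $b$ has the form $v=c_{r+1}\cdots c_i\,c$ with $1\le r\le i$. Since $u$ is a Lyndon word and $c_{i+1}<c$,
$$c_1\cdots c_{i-r+1}\ \le\ c_{r+1}\cdots c_{i+1}\ <\ v.$$
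These three words have the same length, and the first is a prefix of $b$ because $i-r+1\le i$. Hence $b\ll v$, so $b$ is a Lyndon word. By definition $u\ll b$, and transitivity gives $u\ll v$. This proves the first statement.

Now let $b=c_1\cdots c_i\,c$ and $b'=c_1\cdots c_{i'}\,c'$ satisfy $\lambda(b)<\lambda(b')$. If $i>i'$, the two words first differ at position $i'+1$, where $c_{i'+1}<c'$. If $i=i'$, then $c<c'$. In both cases $b\ll b'$. Therefore $\varphi$ preserves $\ll$. It also sends proper prefixes to proper prefixes, so it is strictly increasing.

Finally, $\varphi$ sends letters to Lyndon words. A longer Lyndon word is a product $vw$ of Lyndon words $v<w$. By induction on length, $\varphi(v)<\varphi(w)$ are Lyndon words, and so is their product, by (L2).
\end{proof}

\begin{lemma}\label{lem-parse}
There is a unique factorization $u=c_1b_1\cdots b_t$ with $t\ge0$ and all $b_r\in B(u)$. For each $0\le r\le t$, the prefix $c_1b_1\cdots b_r$ is a Lyndon word.
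\end{lemma}

\begin{proof}
Every non-empty proper suffix $v$ of $u$ satisfies $u\ll v$. It therefore begins with exactly one element of $B(u)$, namely its prefix ending at the first position where it differs from $u$. Starting with $v=c_2\cdots c_N$ and removing these prefixes one at a time gives the factorization.

Let $p=c_1b_1\cdots b_r$ and let $v$ be a non-empty proper suffix of $p$. Then $v$ begins with a non-empty suffix of one of $b_1,\dots,b_r$. By Lemma \ref{lem-blocks}, $u\ll v$. Since $p$ is a prefix of $u$ which is longer than $v$, we get $p\ll v$.
\end{proof}

\begin{definition}
The \emph{code} of $u$ is the word $\kappa(u)=\lambda(b_1)\cdots\lambda(b_t)$ over $X'$.
\end{definition}

\begin{example}
Let $X=\{1<2\}$ with weights $1$, and let $u=1121222$. The factorization is $1\cdot12\cdot12\cdot2\cdot2$, and $\kappa(u)=(1,2)(1,2)(0,2)(0,2)$.
\end{example}

\begin{remark}
The comparisons which produce this factorization are those made in Duval's algorithm \cite{Du}. Passing to an alphabet of Lyndon blocks is in the spirit of Lazard elimination. Here the set of blocks depends on $u$, but the labels belong to a single alphabet $X'$, and this is what makes counting possible.
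\end{remark}

\begin{proposition}\label{pro-code}
The map $u\mapsto(c_1,\kappa(u))$ is injective on the set of all Lyndon words over $X$, and $|u|=|c_1|+|\kappa(u)|$. If $m\ge2$ and $u\in W_m(X)$, then
$$\kappa(u)\in W_{m-1}(X').$$
\end{proposition}

\begin{proof}
The statement about weights is clear. To recover $u$, suppose that $c_1b_1\cdots b_r$ has been written down and that the next label is $(j,c)$. Copy letters from the beginning of the written word to its end, one at a time, until the copied letters have total weight $j$. Then append $c$. Each letter to be copied is available, because the reading position always precedes the writing position. The letters appended in this way form $b_{r+1}$. Hence the map is injective.

Suppose that $\kappa(u)$ contains an $(m-1)$-chain $v_1\cdots v_{m-1}$ starting with its letter number $r+1$. Let $p=c_1b_1\cdots b_r$. Then
$$p\,\varphi(v_1)\cdots\varphi(v_{m-1})$$
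is a prefix of $u$. By Lemma \ref{lem-blocks}, $\varphi(v_1)<\dots<\varphi(v_{m-1})$ are Lyndon words. By Lemma \ref{lem-parse}, $p$ is a Lyndon word. Moreover,
$$p\le u<b_{r+1}\le\varphi(v_1).$$
So this prefix is an $m$-chain, and $u\notin W_m(X)$.
\end{proof}

\subsection{Counting the words without chains}

Fix $s\in(0,1]$. For a set $S$ of letters or words, put
$$Z(S)=\sum_{w\in S}e^{-s|w|}\in[0,\infty].$$
The definition of $X'$ gives
\begin{equation}\label{alph}
Z(X')=\frac{Z(X)}{1-e^{-s}}.
\end{equation}

\begin{lemma}\label{lem-rec}
For every non-empty alphabet $X$ and every $m\ge2$,
$$\log Z(W_m(X))\le Z(X')\,Z(W_{m-1}(X')).$$
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of Lyndon words in $W_m(X)$. By (L1), a word in $W_m(X)$ is determined by the multiset of terms in its Lyndon factorization, and these terms lie in $\mathcal L$. Hence
$$Z(W_m(X))\le\prod_{u\in\mathcal L}\frac1{1-e^{-s|u|}}.$$
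Using $-\log(1-y)\le y/(1-y)$ and $|u|\ge1$, we get
$$\log Z(W_m(X))\le\frac{Z(\mathcal L)}{1-e^{-s}}.$$
By Proposition \ref{pro-code}, $Z(\mathcal L)\le Z(X)\,Z(W_{m-1}(X'))$. Now apply (\ref{alph}).
\end{proof}

\begin{proposition}\label{pro-count}
For $m\ge3$ and $0<s\le1$,
$$\log Z(W_m(X_0))\le\exp^{(m-2)}\left(2k(2/s)^{m-1}\right).$$
\end{proposition}

\begin{proof}
Let $X_{i+1}=X_i'$ and $T=k(2/s)^{m-1}$. Since $1-e^{-s}\ge s/2$, (\ref{alph}) gives $Z(X_i)\le T$ for $0\le i\le m-1$. For $1\le r\le m$, put
$$z_r=Z(W_r(X_{m-r})),\qquad y_r=2Tz_r.$$
We have $z_1=1$, and $z_r\ge1$ because the empty word is counted. For $2\le r\le m$, Lemma \ref{lem-rec} gives
$$\log z_r\le Tz_{r-1}=y_{r-1}/2.$$
Since $2T\le y_{r-1}\le e^{y_{r-1}/2}$, it follows that $y_r\le e^{y_{r-1}}$. Starting from $y_1=2T$, we obtain
$$\log z_m\le y_{m-1}\le\exp^{(m-2)}(2T).$$
\end{proof}

\subsection{Proof of Theorems \ref{th-weak} and \ref{th-Lie}}

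\begin{proof}[Proof of Theorem \ref{th-weak}]
We may assume that $A\ne0$ and that the identity is (\ref{multi}). By Lemma \ref{lem-span}, $\dim V_n\le e^{sn}Z(W_m(X_0))$. Proposition \ref{pro-count} then gives, for all $s\in(0,1]$,
$$\log\dim V_n\le sn+\exp^{(m-2)}\left(2k(2/s)^{m-1}\right).$$
Choose
$$s=2\left(\frac{2k}{\log^{(m-2)}\sqrt n}\right)^{1/(m-1)},$$
so that the last term equals $\sqrt n$. When $n$ is large in terms of $k$ and $m$, we have $0<s\le1$ and $\log^{(m-2)}\sqrt n\ge\frac12\log^{(m-2)}n$. Since $m-1\ge2$, this yields
$$\log\dim V_n\le4n\left(\frac{k}{\log^{(m-2)}n}\right)^{1/(m-1)}+\sqrt n.$$
For large $n$, the second term is at most a quarter of the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-Lie}]
Let $A$ be the adjoint algebra of Example \ref{ex-ad}, with generators $\ad a_1,\dots,\ad a_k$. By the Jacobi identity, every commutator of length at most $n$ lies in $V_na_1+\dots+V_na_k$. Hence $\gamma_L(n)\le k\dim V_n$. Apply Theorem \ref{th-weak} with $m=d-1$.
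\end{proof}

\section{Enveloping algebras}

By Example \ref{ex-U}, Theorem \ref{th-weak} applies directly to $U(L)$. The next statement follows by the usual passage from subexponential growth to the Ore condition. It does not require finite generation.

\begin{theorem}
Let $L$ be a Lie algebra which satisfies a non-trivial identity. Then $U(L)$ is a left and right Ore domain, so it has a classical division ring of fractions. It contains no free associative subalgebra on two generators.
\end{theorem}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $U(L)$ is a domain, and any two non-zero elements $a,b$ lie in $U(L_0)\subset U(L)$ for some finitely generated subalgebra $L_0$. Let $V_n$ be the corresponding filtration of $U(L_0)$, and choose $r\ge1$ with $a,b\in V_r$.

If $aU(L)\cap bU(L)=0$, then $aV_n\oplus bV_n\subset V_{n+r}$ for all $n$, so $\dim V_{rn}\ge2^n$. The same lower bound holds if $U(L)a\cap U(L)b=0$, or if $a,b$ freely generate a free subalgebra. In each case it contradicts Theorem \ref{th-weak}.
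\end{proof}

Since the constants in Theorem \ref{th-weak} do not depend on the algebra, we also obtain F\o lner subspaces of uniformly bounded size.

\begin{corollary}\label{cor-Fol}
For all $k,d$ and $\epsilon>0$ there is $N$ with the following property. If $L$ is generated by $k$ elements and satisfies a non-trivial identity of degree at most $d$, then in $U(L)$ we have
$$\dim V_{n+1}\le(1+\epsilon)\dim V_n\quad\text{for some }n\le N.$$
\end{corollary}

\begin{proof}
Otherwise $\dim V_N\ge(1+\epsilon)^N$. For $N$ large in terms of $k,d,\epsilon$, this contradicts Theorem \ref{th-weak} with $m=\max\{d,3\}$.
\end{proof}

\begin{remark}
In this sense an identity forces a Lie algebra to be uniformly amenable. A law does not force a group to be amenable, as Adyan showed for free Burnside groups of large odd exponent \cite{Ad}.
\end{remark}

\section{Other examples: groups with a law and pro-$p$ groups}

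Let $G$ be a group and let $I$ be the augmentation ideal of $K[G]$. When $G$ is finitely generated, its \emph{graded growth} over $K$ is the function
$$n\mapsto\dim K[G]/I^{n+1}.$$
If $g_1,\dots,g_k$ generate $G$, the classes of the $g_i-1$ generate the graded algebra $\bigoplus_nI^n/I^{n+1}$, and the graded growth is the function $\dim V_n$ for this algebra. For a topologically finitely generated pro-$p$ group $P$, we make the same definition using the completed group algebra $\mathbb F_p[[P]]$ and the closed powers of its augmentation ideal.

When $K=\mathbb F_p$, let $D_n=\{g\in G:g-1\in I^n\}$. Let $L_p(G)$ be the Lie subalgebra of $\bigoplus_nD_n/D_{n+1}$ generated by $D_1/D_2$. The map $g\mapsto g-1$ identifies $L_p(G)$ with the Lie subalgebra of $\bigoplus_nI^n/I^{n+1}$ generated by $I/I^2$. We use the following result.

\begin{theorem}[Wilson and Zelmanov \cite{WZ}]\label{th-WZ}
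Let $H$ be a subgroup of finite index in a group $G$, let $t_1,\dots,t_r\in G$, and let $w$ be a non-trivial element of the free group of rank $r$. Assume that $w(t_1h_1,\dots,t_rh_r)=1$ for all $h_1,\dots,h_r\in H$. Then, for every prime $p$, the Lie algebra $L_p(G)$ satisfies a non-trivial identity.
\end{theorem}

\begin{theorem}\label{th-groups}
In each of the following cases there is an integer $q$ such that the graded growth is at most $\exp(n/\log^{(q)}n)$ for all large $n$:
\begin{enumerate}
\item a finitely generated group $G$ which satisfies a non-trivial law, over any field $K$;
\item a topologically finitely generated pro-$p$ group $P$ which contains no abstract free subgroup of rank two.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound in Theorem \ref{th-weak} is eventually less than $\exp(n/\log^{(m-1)}n)$, so it suffices to find a weak identity in the graded algebra.

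In the first case, Theorem \ref{th-WZ} with $H=G$ provides one when $K=\mathbb F_p$. For a general field, $K[G]/I^{n+1}$ is obtained by tensoring the corresponding quotient of $\mathbb Z[G]$ with $K$. That quotient is a finitely generated abelian group. Hence the dimension over $K$ equals the dimension over $\mathbb F_p$ if $K$ has characteristic $p$, and is at most the dimension over $\mathbb F_2$ if $K$ has characteristic $0$.

In the second case, $P\times P$ is the union of the closed sets
$$\{(g,h):w(g,h)=1\},$$
where $w$ ranges over the countably many non-trivial elements of the free group of rank two. By Baire's theorem, one of these sets contains $t_1H\times t_2H$ for an open subgroup $H$. Theorem \ref{th-WZ} therefore applies to $P$, viewed as an abstract group. The map $\mathbb F_p[P]\to\mathbb F_p[[P]]$ induces a homomorphism of graded algebras which is onto in degree one. So the identity of $L_p(P)$ is a weak identity in the graded algebra of $\mathbb F_p[[P]]$.
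\end{proof}

\begin{remark}
Golod--Shafarevich pro-$p$ groups have exponential graded growth. For these groups, the existence of abstract free subgroups is due to Wilson and Zelmanov \cite{WZ}, and Zelmanov \cite{Ze} proved that they even contain free pro-$p$ subgroups. Theorem \ref{th-groups} gives the first conclusion from exponential graded growth alone, with no assumption on a presentation. It does not give the second.
\end{remark}

Two questions are not settled by this work. The first concerns the number of iterated logarithms. Theorem \ref{th-Lie} places an identity of degree $d$ at level at most $d$ of Petrogradsky's scale, whereas the examples (\ref{solv}) reach only level $\lfloor\log_2d\rfloor$. We do not know the optimal level. The second is the question of de Cornulier and Mann \cite{CM} whether a residually finite group with a law must be amenable. Corollary \ref{cor-Fol} proves a Lie algebra counterpart, but Theorem \ref{th-groups} controls only the graded algebra of a group and does not produce F\o lner sets in the group itself.

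\end{document}
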